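\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\Qb{\overline{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\VV{{\mathbb V}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\SO}{SO}
\def\geq{\geqslant}
\def\leq{\leqslant}

\title[Noether--Lefschetz loci on threefolds]{Density and non--density of Noether--Lefschetz loci on projective threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

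\begin{abstract}
Let $H$ be an ample line bundle on a smooth complex projective threefold $X$. For $m\gg0$ we give a numerical condition which is necessary and sufficient for the Noether--Lefschetz locus of $|mH|$ to be dense, provided that the pair $(X,H)$ is not one of the countably many that can be defined over $\Qb$. If $X$ is not uniruled, the condition says that the canonical bundle is trivial. Whenever the condition fails, the Noether--Lefschetz theorem holds on a nonempty Zariski open subset of $|mH|$. We also prove that a very general complete intersection threefold of general type has, in every degree, a nonempty Zariski open set of hypersurface sections with Picard group $\ZZ$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth irreducible projective threefold with a very ample line bundle $L$, and let $U(L)\subset|L|$ be the open set of smooth surfaces. Every $S\in U(L)$ has Picard number $\rho(S)\geq\rho(X)$. The \emph{Noether--Lefschetz locus} is
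\[
\NL(X,L):=\{S\in U(L)\;|\;\rho(S)>\rho(X)\}.
\]
If $L$ is positive enough, the Noether--Lefschetz theorem says that this is a countable union of proper closed subvarieties (see, e.g., \cite[Ch.~3]{Vo2}).

It is a classical problem to decide whether these subvarieties are dense. For $\PP^3$ they are, by Ciliberto, Harris and Miranda and by Green \cite{CHM}. Density has since been established for many other threefolds, see \cite{Kim,Vo3,To,BGL}. It is the mechanism behind the proofs of the integral Hodge conjecture by Voisin \cite{Vo3} for uniruled and Calabi--Yau threefolds, and by Totaro \cite{To} for threefolds of Kodaira dimension zero with $p_g>0$. In the opposite direction, Baldi, Klingler and Ullmo \cite{BKU1,BKU2} proved that the components of larger dimension than expected, \emph{along which the periods vary}, are not Zariski dense. Their theorem says nothing about the other components, such as isolated points. We know of no earlier example of a threefold whose whole Noether--Lefschetz locus was shown not to be dense in large degree.

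We treat the problem for an arbitrary \emph{polarized threefold} $(X,H)$, that is, $X$ is as above and $H$ is an ample line bundle. Let $\Aut(X,H)$ be the group of automorphisms $g$ of $X$ with $g^*H\simeq H$, and set
\begin{equation}\label{eq:delta}
\delta(m):=\frac{m^2}{2}\,K_X\cdot H^2-2\chi(\cO_X)-p_g(X)+\dim\Aut(X,H)+1 .
\end{equation}
We say that $(X,H)$ is \emph{defined over $\Qb$} if it is isomorphic to the complexification of a polarized threefold over $\Qb$. Only countably many polarized threefolds have this property. For all the others the problem has the following answer.

\begin{thm}\label{thm:main}
Let $(X,H)$ be a polarized threefold. There is an integer $m_0$ such that for all $m\geq m_0$:
\begin{itemize}
\item[(i)] if $\delta(m)\leq0$, then $\NL(X,mH)$ is dense in $|mH|$ in the Euclidean topology;
\item[(ii)] if $\delta(m)>0$ and $(X,H)$ is not defined over $\Qb$, then $\NL(X,mH)$ lies in a proper Zariski closed subset of $|mH|$.
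\end{itemize}
\end{thm}

Thus the sign of $K_X\cdot H^2$ decides, and the remaining terms of \eqref{eq:delta} matter only when $K_X\cdot H^2=0$. Part (i) will follow from a general density theorem of Eterovi\'c--Scanlon \cite{ES} and Khelifa--Urbanik \cite{KU}. The main new statement is (ii). It gives a converse to the density theorems for threefolds with trivial canonical bundle:

\begin{corollary}\label{cor:CY}
Let $(X,H)$ be a polarized threefold that is not defined over $\Qb$, with $X$ not uniruled. For $m\gg0$, the locus $\NL(X,mH)$ is Zariski dense in $|mH|$ if and only if $\omega_X\simeq\cO_X$.
\end{corollary}

We do not settle the case in which $\delta(m)>0$ and $(X,H)$ is defined over $\Qb$. There the conclusion of (ii) is predicted by the Zilber--Pink conjecture of \cite{BKU1}, but our argument does not apply.

Our second result concerns complete intersections, for which no lower bound on the degree is needed.

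\begin{thm}\label{thm:ci}
Let $X\subset\PP^n$ be a complete intersection threefold of general type, whose equations have coefficients that are algebraically independent over $\QQ$. For every $m\geq1$ there is a nonempty Zariski open subset of $|\cO_X(m)|$ all of whose members $S$ are smooth and satisfy $\Pic(S)=\ZZ[\cO_S(1)]$.
\end{thm}

For instance, this applies to a very general hypersurface of degree at least $6$ in $\PP^4$. In Theorems \ref{thm:main}(ii) and \ref{thm:ci} one cannot hope for the Noether--Lefschetz locus to be closed (cf. Proposition \ref{prop:notclosed}).

The plan of the proof of Theorem \ref{thm:main}(ii) is as follows. We view $X$ as the generic member of a family over $\Qb$. A surface in $X$ with an extra divisor class then deforms along with $X$ and keeps that class, even if it is an isolated point of $\NL(X,mH)$. An infinitesimal Torelli theorem shows that its periods vary in the process. The inequality $\delta(m)>0$ says that these deformations fill a locus of larger dimension than expected, so that \cite{BKU1} applies. Spreading out isolated points in this way is a known device in the theory of unlikely intersections, see Bombieri--Masser--Zannier \cite{BMZ} for tori and Klingler--Tayou \cite{KT} for variations of Hodge structure. We prove the version we need in \S\ref{sec:basics}. The Torelli theorem, proved in \S\ref{sec:periods}, adapts an argument of Green \cite{Gr} to vanishing cohomology and to deformations of the pair $(X,S)$.

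Theorem \ref{thm:main} and Corollary \ref{cor:CY} are proved in \S\ref{sec:pf1}, and Theorem \ref{thm:ci} in \S\ref{sec:pf2}. In \S\ref{sec:final} we give some examples, among them a rational threefold on which both behaviours occur.

\medskip
All varieties are complex unless another ground field is named.

\section{Basics on Noether--Lefschetz loci}\label{sec:basics}

For $S\in U(L)$, the \emph{vanishing cohomology} $H^2_v(S,\QQ)$ is the kernel of the Gysin map $H^2(S,\QQ)\to H^4(X,\QQ)$. There is an orthogonal decomposition of Hodge structures
\[
H^2(S,\QQ)=H^2(X,\QQ)\oplus H^2_v(S,\QQ),
\]
and the intersection form polarizes the second summand (see \cite[\S2.3]{Vo2}). By the Lefschetz theorem on $(1,1)$--classes, $S$ lies in $\NL(X,L)$ if and only if $H^2_v(S,\QQ)$ contains a nonzero Hodge class. The space $H^{2,0}_v(S)$ is the kernel of the Gysin map $H^0(\omega_S)\to H^1(\omega_X)$. Hence it is the image of $H^0(\omega_X\otimes L)\to H^0(\omega_S)$, and its dimension is
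\begin{equation}\label{eq:p}
p:=h^0(\omega_X\otimes L)-p_g(X).
\end{equation}

Let $\VV$ be a polarized integral variation of Hodge structure on a smooth irreducible quasi--projective variety $T$. For a closed irreducible subvariety $Y\subset T$ we denote by $G_Y$ its generic Mumford--Tate group and by $D_Y$ the corresponding Mumford--Tate domain. We denote by $\pd(Y)$ its \emph{period dimension}, that is, the generic rank of the differential of the period map restricted to $Y$. The subvariety $Y$ is \emph{special} if it is maximal among those with the same generic Mumford--Tate group. By \cite{CDK}, every $Y$ lies in a special subvariety $Z$ with $G_Z=G_Y$ and $D_Z=D_Y$.

We will call $\VV$ \emph{large} if it has weight two and Hodge numbers $(p,q,p)$ with $p\geq2$ and $q\geq1$, and the Zariski closure of its monodromy group contains the group $\SO(V)$ of a rational fiber $V$. In this case the derived group of $G_T$ is $\SO(V)$, and the adjoint group of $G_T$ is simple, as $\dim V\geq5$. Moreover $D_T$ is open in the full period domain, so that
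\begin{equation}\label{eq:dimD}
\dim D_T=pq+\binom p2 .
\end{equation}

\begin{lemma}\label{lem:large}
If the number $p$ in \eqref{eq:p} is at least $2$, then the vanishing cohomology is a large variation on $U(L)$.
\end{lemma}

\begin{proof}
The space $V=H^2_v(S,\QQ)$ is spanned by vanishing cycles, which have square $-2$, and the monodromy acts absolutely irreducibly on it \cite[\S3.2]{Vo2}. The intersection form is positive on the real part of $H_v^{2,0}\oplus H_v^{0,2}$. Hence it is indefinite and $q\geq1$. A finite group would preserve a definite form as well, which would be proportional to the intersection form by irreducibility. So the monodromy group is infinite. By Deligne's theorem \cite[Thm.~4.4.1]{De}, it is then Zariski dense in the orthogonal group.
\end{proof}

We will use the following two results, both of which rest on the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}.

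\begin{thm}\label{thm:cited}
Let $\VV$ be a large variation on $T$.
\begin{itemize}
\item[(i)] There is a proper closed subset of $T$ containing all special subvarieties $Z$ such that $\pd(Z)>0$ and
\[
\dim D_Z-\pd(Z)<\dim D_T-\pd(T).
\]
\item[(ii)] If $\pd(T)\geq p$, then the points $t\in T$ such that $\VV_{t}\otimes\QQ$ contains a nonzero Hodge class are dense in the Euclidean topology.
\end{itemize}
\end{thm}

Part (i) is the geometric Zilber--Pink theorem \cite[Thm.~3.1]{BKU1} in the case of a simple adjoint group. Part (ii) is the density theorem of \cite{KU} (see also \cite{ES}), applied to the Hodge subdatum on which a given rational vector is of type $(1,1)$. By \eqref{eq:dimD}, the domain of this subdatum has codimension $p$.

We now pass to families. Let $B$ be a smooth irreducible affine variety over $\Qb$, and let $f:\cX\to B$ be a smooth projective family of irreducible threefolds over $\Qb$. Let $\cL$ be a relatively very ample line bundle such that $f_*\cL$ is locally free and commutes with base change. The smooth members of the linear systems $|\cL_t|$ form a smooth irreducible variety $\cU$ over $\Qb$, with a smooth morphism
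\[
\pi:\cU\longrightarrow B .
\]
We use the same letters for the associated complex varieties. The vanishing cohomology is a polarized variation $\VV$ on $\cU$. By Lemma \ref{lem:large} it is large if $p\geq2$. We call a complex point of an irreducible $\Qb$--variety \emph{generic} if it lies on no proper closed subvariety defined over $\Qb$.

\begin{prop}\label{prop:spread}
In the above situation assume that $p\geq2$. Let $\mu$ be an integer such that, at every point of $\cU$, the differential of the period map has rank at most $\mu$ on the tangent space to the fiber of $\pi$. If
\[
\mu<p\qquad\text{and}\qquad\mu<\pd(\cU),
\]
then $\NL(\cX_b,\cL_b)$ is not Zariski dense in $|\cL_b|$ for any generic point $b\in B$.
\end{prop}

\begin{proof}
Let $\cU^\circ\subset\cU$ be the nonempty Zariski open set where the differential of the period map has its maximal rank $\pd(\cU)$. Let $\cU'\subsetneq\cU$ be a closed subset as in Theorem \ref{thm:cited}(i).

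Take $u\in\NL(\cX_b,\cL_b)\subset\pi^{-1}(b)$, and let $Y_u\subset\cU$ be the smallest closed subvariety defined over $\Qb$ that contains $u$. It is irreducible, and it dominates $B$ because $b$ is generic. We claim that
\begin{equation}\label{eq:claim}
Y_u\subset\cU'\cup(\cU\setminus\cU^\circ).
\end{equation}

We may assume that $Y_u$ meets $\cU^\circ$. At a general point $y$ of $Y_u$, the map $T_yY_u\to T_{\pi(y)}B$ is onto. Thus $T_y\cU$ is the sum of $T_yY_u$ and the tangent space to the fiber of $\pi$. It follows that $\pd(Y_u)\geq\pd(\cU)-\mu$, whence
\begin{equation}\label{eq:pdY}
\pd(Y_u)>0\qquad\text{and}\qquad\pd(Y_u)>\pd(\cU)-p .
\end{equation}

The generic points of $Y_u$ are the conjugates of $u$ under $\Aut(\CC/\Qb)$. Conjugation changes neither the Picard number of the surface nor that of the threefold. So $\VV_y\otimes\QQ$ contains a nonzero Hodge class $\lambda$ for every generic $y\in Y_u$. These points form the complement of countably many proper subvarieties of $Y_u$. Therefore we can choose $y$ with Mumford--Tate group $G_{Y_u}$. This group preserves the line $\QQ\lambda$, so that $\lambda$ is of type $(1,1)$ at every point of $D_{Y_u}$. Applying \eqref{eq:dimD} to the period domain of $\lambda^\perp$, we get
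\[
\dim D_{Y_u}\leq\dim D_{\cU}-p .
\]
Let $Z\supset Y_u$ be a special subvariety with $D_Z=D_{Y_u}$. By \eqref{eq:pdY} we have $\pd(Z)\geq\pd(Y_u)>0$ and
\[
\dim D_Z-\pd(Z)\leq\dim D_\cU-p-\pd(Y_u)<\dim D_\cU-\pd(\cU).
\]
Hence $Z\subset\cU'$, which proves \eqref{eq:claim}.

Let $Y$ be the Zariski closure of the union of all the $Y_u$. It is defined over $\Qb$, and $Y\neq\cU$ by \eqref{eq:claim}. Then $\pi(\cU\setminus Y)$ is a nonempty open subset of $B$ defined over $\Qb$, so it contains $b$. Thus $Y\cap\pi^{-1}(b)$ is a proper closed subset of $\pi^{-1}(b)$, and it contains $\NL(\cX_b,\cL_b)$.
\end{proof}

\section{Surfaces of high degree and their periods}\label{sec:periods}

In this section $(X,H)$ is any polarized threefold and $L=H^{\otimes m}$ is very ample. Let $\Sigma$ be the Atiyah bundle of $L$, that is, the sheaf of differential operators of order at most one from $L$ to itself. The symbol gives an exact sequence
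\[
0\longrightarrow\cO_X\longrightarrow\Sigma\longrightarrow T_X\longrightarrow0 .
\]
Operators on $H$ act on $L$ by the Leibniz rule, and this identifies $\Sigma$ with the Atiyah bundle of $H$. In particular $\Sigma$ does not depend on $m$. Its global sections form the Lie algebra of the group of automorphisms of $X$ with a lift to $H$, so that
\begin{equation}\label{eq:h0Sigma}
h^0(\Sigma)=\dim\Aut(X,H)+1 .
\end{equation}

We consider two conditions on $m$:
\begin{itemize}
\item[(a)] $H^i(\wedge^{j+1}\Sigma\otimes L^{-j})=0$ for $i\leq2$ and $j\in\{1,2,3\}$;
\item[(b)] the multiplication map $H^0(\omega_X\otimes L)\otimes H^0(\omega_X\otimes L^2)\to H^0(\omega_X^2\otimes L^3)$ is onto.
\end{itemize}
Both hold for $m\gg0$. For (a) use Serre duality and Serre vanishing. For (b) apply Serre vanishing on $X\times X$ to the ample line bundle $H\boxtimes H^2$ and to the ideal of the diagonal twisted by $\omega_X\boxtimes\omega_X$.

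Let $S\in U(L)$ have equation $s\in H^0(L)$. As $S$ is smooth, the map $P\mapsto P(s)$ from $\Sigma$ to $L$ is surjective. We obtain an exact sequence
\begin{equation}\label{eq:W}
0\longrightarrow W\longrightarrow\Sigma\longrightarrow L\longrightarrow0 .
\end{equation}
The symbol identifies $W$ with the rank--three bundle $T_X(-\log S)$, so there is also an exact sequence
\begin{equation}\label{eq:WS}
0\longrightarrow T_X\otimes L^{-1}\stackrel{s}{\longrightarrow}W\longrightarrow T_S\longrightarrow0 .
\end{equation}
The first order deformations of the pairs $(X,S)$ and $(X,L)$ are parametrized by $H^1(W)$ and $H^1(\Sigma)$, respectively. The maps $H^1(W)\to H^1(\Sigma)$ and $H^1(W)\to H^1(T_S)$ are the forgetful ones, and the coboundary $H^0(L)\to H^1(W)$ gives the Kodaira--Spencer map of $|L|$ (see \cite[\S\S3.3--3.4]{Se}).

\begin{prop}\label{prop:torelli}
Assume {\rm(a)} and {\rm(b)}, and let $S\in U(L)$. Then:
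\begin{itemize}
\item[(i)] $H^0(W)=0$;
\item[(ii)] if $\xi\in H^1(W)$ is nonzero and $\bar\xi\in H^1(T_S)$ is its image, then the cup product with $\bar\xi$ is a nonzero map $H^{2,0}_v(S)\to H^1(T_S\otimes\omega_S)$.
\end{itemize}
\end{prop}

\begin{proof}
Taking exterior powers in \eqref{eq:W}, we get exact sequences
\begin{gather}
0\longrightarrow\wedge^2W\otimes L^{-1}\longrightarrow\wedge^2\Sigma\otimes L^{-1}\stackrel{c}{\longrightarrow}W\longrightarrow0,\label{eq:K1}\\
0\longrightarrow\wedge^3W\otimes L^{-2}\longrightarrow\wedge^3\Sigma\otimes L^{-2}\longrightarrow\wedge^2W\otimes L^{-1}\longrightarrow0,\label{eq:K2}
\end{gather}
where $c(P\wedge P')=P(s)P'-P'(s)P$. We also have
\[
\wedge^3W\otimes L^{-2}\simeq\wedge^4\Sigma\otimes L^{-3}\simeq\omega_X^{-1}\otimes L^{-3}.
\]
For any line bundle $A$, the coboundaries of \eqref{eq:K1} and \eqref{eq:K2} twisted by $A$ compose to a map
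\[
\partial_A:H^i(W\otimes A)\longrightarrow H^{i+2}(\omega_X^{-1}\otimes L^{-3}\otimes A).
\]
These maps commute with multiplication by sections of line bundles. By (a), the map $\partial_{\cO_X}$ is injective for $i\in\{0,1\}$, and its target vanishes for $i=0$. This proves (i).

Next we check that
\begin{equation}\label{eq:kills}
\partial_A\text{ vanishes on the image of }H^1(T_X\otimes L^{-1}\otimes A)\to H^1(W\otimes A).
\end{equation}
For a local vector field $v$, choose an operator $P_v$ with symbol $v$. The section $1\wedge P_v$ of $\wedge^2\Sigma$ depends only on $v$, and it does so $\cO_X$--linearly. The operator $c(1\wedge P_v)=sP_v-P_v(s)\cdot1$ has symbol $sv$. So the inclusion in \eqref{eq:WS} factors through $c$. The coboundary of \eqref{eq:K1} therefore kills the image in \eqref{eq:kills}, as asserted.

To prove (ii), suppose that $\bar\xi$ annihilates $H^{2,0}_v(S)$. Put $A=\omega_X\otimes L$, so that $A|_S\simeq\omega_S$. For $\Omega\in H^0(A)$, the class $\Omega\xi\in H^1(W\otimes A)$ maps to $\Omega|_S\cdot\bar\xi=0$ in $H^1(T_S\otimes\omega_S)$. By \eqref{eq:WS} and \eqref{eq:kills},
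\[
\Omega\cdot\partial_{\cO_X}(\xi)=\partial_A(\Omega\xi)=0\quad\text{in }H^3(L^{-2}).
\]
By Serre duality, $\partial_{\cO_X}(\xi)$ is a linear form on $H^0(\omega_X^2\otimes L^3)$. The last equation says that it vanishes on $\Omega\cdot H^0(\omega_X\otimes L^2)$. Since $\Omega$ is arbitrary, (b) gives $\partial_{\cO_X}(\xi)=0$, whence $\xi=0$.
\end{proof}

\begin{corollary}\label{cor:rank}
Assume {\rm(a)} and {\rm(b)}. For any deformation of the pair $(X,S)$ over a smooth base, the differential of the period map of the vanishing cohomology has, at the point $(X,S)$, the same rank as the Kodaira--Spencer map to $H^1(W)$. In particular, at every point of $U(L)$ its rank is $h^0(L)-h^0(\Sigma)$.
\end{corollary}

\begin{proof}
By Griffiths, the differential of the period map is given by cup product with the Kodaira--Spencer class of $S$. So the first assertion follows from Proposition \ref{prop:torelli}(ii). By \eqref{eq:W} and Proposition \ref{prop:torelli}(i), the image of $H^0(L)\to H^1(W)$ has dimension $h^0(L)-h^0(\Sigma)$, which gives the second one.
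\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf1}

Choose $m_0$ such that, for all $m\geq m_0$, the line bundle $L=H^{\otimes m}$ is very ample and has no higher cohomology, conditions (a) and (b) of \S\ref{sec:periods} hold, and $p\geq2$. Fix such an $m$ and set
\[
\mu:=h^0(L)-h^0(\Sigma).
\]
Kodaira vanishing, Serre duality and Riemann--Roch give
\[
h^0(\omega_X\otimes L)-h^0(L)=-\chi(L^{-1})-\chi(L)=\tfrac12K_X\cdot L^2-2\chi(\cO_X).
\]
Together with \eqref{eq:p} and \eqref{eq:h0Sigma}, this yields
\begin{equation}\label{eq:pmu}
\delta(m)=p-\mu .
\end{equation}

\subsection{The case $\delta(m)\leq0$}
The vanishing cohomology is a large variation on $U(L)$ by Lemma \ref{lem:large}. Its period dimension is $\mu$ by Corollary \ref{cor:rank}, and $\mu\geq p$ by \eqref{eq:pmu}. Part (i) now follows from Theorem \ref{thm:cited}(ii).

\subsection{The case $\delta(m)>0$}
The pair $(X,H)$ is defined over a finitely generated $\Qb$--subalgebra of $\CC$. After localizing it, we obtain a smooth irreducible affine $\Qb$--variety $B$, a smooth projective family $f:\cX\to B$ of irreducible threefolds with a relatively ample line bundle $\cH$, and a generic point $b\in B$ such that $(\cX_b,\cH_b)\simeq(X,H)$.

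We may shrink $B$ over $\Qb$ without losing the point $b$. In this way any given finite set of vector bundles on $\cX$ may be assumed to have locally free higher direct images commuting with base change. Likewise, any given finite set of maps between vector bundles on $B$ may be assumed to have constant rank. We may therefore suppose that $\cL:=\cH^{\otimes m}$ is as in \S\ref{sec:basics}, that (a) and (b) hold on all fibers, and that $p$ and $\mu$ are the same for all fibers.

\begin{lemma}\label{lem:KS}
If $(X,H)$ is not defined over $\Qb$, then the Kodaira--Spencer map $\kappa_b:T_bB\to H^1(X,\Sigma)$ is nonzero.
\end{lemma}

\begin{proof}
The relative and absolute Atiyah bundles of $\cH$ fit in an exact sequence
\[
0\longrightarrow\Sigma_{\cX/B}\longrightarrow\Sigma_{\cX}\longrightarrow f^*T_B\longrightarrow0 .
\]
After shrinking $B$, its coboundary $\kappa:T_B\to R^1f_*\Sigma_{\cX/B}$ is a map of vector bundles with fiber $\kappa_b$ at $b$. It is defined over $\Qb$, so $\kappa_b=0$ forces $\kappa=0$. In that case, as $B$ is affine, every vector field on $B$ lifts to a section of $\Sigma_\cX$. Since $f$ is proper, such a section can be integrated for small times near any fiber, and its flow gives isomorphisms between the pairs $(\cX_t,\cH_t)$. The isomorphism class of $(\cX_t,\cH_t)$ is then locally constant, hence constant, on $B(\CC)$. Taking $t\in B(\Qb)$, we see that $(X,H)$ is defined over $\Qb$.
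\end{proof}

Assume now that $(X,H)$ is not defined over $\Qb$, and consider $\pi:\cU\to B$ as in \S\ref{sec:basics}. By Corollary \ref{cor:rank}, the differential of the period map has rank $\mu$ on all tangent spaces to the fibers of $\pi$. By \eqref{eq:pmu} we have $\mu<p$.

Let $u\in\pi^{-1}(b)$, and let $K\subset H^1(W)$ be the image of $T_u\cU$ under the Kodaira--Spencer map. Then $K$ contains the image of $H^0(L)$, which is the $\mu$--dimensional kernel of $H^1(W)\to H^1(\Sigma)$. Since $\pi$ is smooth, the image of $K$ in $H^1(\Sigma)$ is the image of $\kappa_b$, which is nonzero by Lemma \ref{lem:KS}. Corollary \ref{cor:rank} gives
\[
\pd(\cU)\geq\dim K\geq\mu+1 .
\]
So Proposition \ref{prop:spread} applies, and $\NL(X,L)$ is not Zariski dense. This proves part (ii) and completes the proof of Theorem \ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:CY}]
As $X$ is not uniruled, $K_X$ is pseudoeffective by \cite{BDPP}. Hence $K_X\cdot H^2\geq0$, with equality only if $K_X$ is numerically trivial. If $K_X\cdot H^2>0$, then $\omega_X$ is nontrivial and $\delta(m)>0$ for $m\gg0$.

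Suppose that $K_X$ is numerically trivial. Then $\chi(\cO_X)=c_1c_2/24=0$. The linear algebraic group $\Aut(X,H)$ is finite, for otherwise the orbits of a one--parameter subgroup would make $X$ uniruled. Thus $\delta(m)=1-p_g(X)$, which is $0$ if $\omega_X\simeq\cO_X$ and $1$ otherwise. In all cases the assertion follows from Theorem \ref{thm:main}.
\end{proof}

\section{Proof of Theorem \ref{thm:ci}}\label{sec:pf2}

Let $d_1,\ldots,d_{n-3}$ be the degrees of the equations of $X$. Since $X$ is of general type,
\[
e:=\sum_i d_i-n-1\geq1 .
\]
Let $B$ be a nonempty affine open subset, defined over $\Qb$, of the space of tuples of forms of these degrees that cut out a smooth threefold. Let $\cX\to B$ be the universal family and $\cL=\cO_{\cX}(m)$. By assumption $X=\cX_b$ for a generic point $b\in B$. We will check the hypotheses of Proposition \ref{prop:spread}.

Let $S$ be the surface corresponding to a point $u\in\cU$, and write $h(t):=h^0(\cO_S(t))$. If $C$ is a smooth hyperplane section of $S$, then $h(t)-h(t-1)=h^0(\cO_C(t))$, because $S$ is a complete intersection. For $t\geq2$ we have $h^0(\cO_C(t))>h^0(\cO_C(1))=h(1)-1$. Consequently $h$ is strictly increasing for $t\geq0$, and
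\begin{equation}\label{eq:h}
h(t)\geq t\,h(1)\qquad\text{for all }t\geq1 .
\end{equation}
We take $\mu:=\dim|\cO_X(m)|=h(m)$, which is the dimension of the fibers of $\pi$. As $H^2(\cO_X)=0$, we have
\[
p=h^0(\omega_S)=h(m+e)>\mu\geq2 .
\]

It remains to bound $\pd(\cU)$ from below. All sections of $\cO_S(t)$ come from $\PP^n$, so the characteristic map
\[
T_u\cU\longrightarrow H^0(N_{S/\PP^n})=H^0(\cO_S(m))\oplus\bigoplus_iH^0(\cO_S(d_i))
\]
is onto. The kernel of $H^0(N_{S/\PP^n})\to H^1(T_S)$ is a quotient of $H^0(T_{\PP^n}|_S)$, which has dimension $(n+1)h(1)-1$ by the Euler sequence. Moreover, smooth complete intersection surfaces with ample canonical bundle satisfy the infinitesimal Torelli theorem: the map $H^1(T_S)\to\operatorname{Hom}(H^{2,0}(S),H^{1,1}(S))$ is injective (see \cite{Fl}). Using \eqref{eq:h}, we find
\[
\pd(\cU)\geq h(m)+\sum_ih(d_i)-(n+1)h(1)+1\geq\mu+e\,h(1)+1>\mu .
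\]

By Proposition \ref{prop:spread}, all surfaces $S$ in a nonempty Zariski open subset of $|\cO_X(m)|$ are smooth with $\rho(S)=1$. By the Lefschetz hyperplane theorem, $S$ is simply connected and the hyperplane class is primitive in $H^2(S,\ZZ)$. Therefore $\Pic(S)=\ZZ[\cO_S(1)]$. \qed

\section{Examples, and the number of components}\label{sec:final}

We first look at the borderline case of Corollary \ref{cor:CY}.

\begin{example}
Let $X$ be the product of an Enriques surface and an elliptic curve $E$ with transcendental $j$--invariant. As $E$ is the Albanese variety of $X$, no pair $(X,H)$ is defined over $\Qb$. The canonical bundle has order two, so $\delta(m)=1$ for all $H$ and $m$. Thus the Noether--Lefschetz loci of large degree are not Zariski dense, although the count of parameters fails only by one. On the double cover of $X$ defined by $\omega_X$ they are dense. This should be compared with the theorem of Benoist and Ottem \cite{BO} that the integral Hodge conjecture fails on $X$ when $E$ is very general.
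\end{example}

On a uniruled threefold the answer may depend on the polarization.

\begin{example}
Let $X$ be the blow--up of $\PP^3$ at the $64$ common zeros of three quartics with algebraically independent coefficients. Denote by $\ell$ the pullback of the class of a plane and by $E$ the sum of the exceptional divisors. If $X$ had a model over $\Qb$, so would the morphism given by $|\ell|$, and the $64$ points would be projectively equivalent to algebraic ones. This is impossible, because nets of quartics depend on $96>15$ parameters.

The pair of linear systems $|\ell|$ and $|4\ell-E|$ embeds $X$ in $\PP^3\times\PP^2$. Hence $H_t:=t\ell-E$ is very ample for $t\geq5$, and
\[
K_X\cdot H_t^2=128-4t^2 .
\]
By Theorem \ref{thm:main}, for $m\gg0$ the locus $\NL(X,mH_t)$ is dense if $t\geq6$, and it is not Zariski dense if $t=5$.
\end{example}

Finally we show that non--density cannot be improved to finiteness of the number of components. The argument pulls back surfaces under a finite map, in the spirit of Voisin's counterexample to a conjecture of Harris \cite{Vo1}.

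\begin{prop}\label{prop:notclosed}
Let $(X,H)$ be a polarized threefold with $H$ very ample, and let $m\geq4$. Then $\NL(X,mH)$ is not closed in $U(mH)$. In particular it is not a finite union of closed subvarieties.
\end{prop}

\begin{proof}
Choose a finite morphism $g:X\to\PP^3$ with $g^*\cO_{\PP^3}(1)\simeq H$. Let $\Lambda$ be the nonempty open set of smooth surfaces $S_0\subset\PP^3$ of degree $m$ such that $S=g^*S_0$ is smooth. We view $\Lambda$ as a subset of $U(mH)$.

If $S_0$ carries a nonzero primitive Hodge class $\lambda$, then $g^*\lambda$ is a nonzero Hodge class on $S$. It lies in $H^2_v(S,\QQ)$, since
\[
g^*\lambda\cdot\alpha|_S=\lambda\cdot(g_*\alpha)|_{S_0}=0\qquad\text{for all }\alpha\in H^2(X,\QQ).
\]
By the density theorem for $\PP^3$ \cite{CHM}, the set $\NL(X,mH)\cap\Lambda$ is dense in $\Lambda$.

On the other hand, Ravindra and Srinivas \cite{RS} proved the following. If $\varphi:X\to\PP^N$ is a finite morphism and $(\varphi_*\omega_X)(1)$ is globally generated, then $\Pic(X)\to\Pic(S)$ is an isomorphism for the preimage $S$ of a very general hyperplane. This applies to the composition of $g$ with the $m$--th Veronese embedding, because $g_*\omega_X$ is $4$--regular by Kodaira vanishing. So the very general point of $\Lambda$ does not belong to $\NL(X,mH)$, although it lies in its closure.
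\end{proof}

\end{document}
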